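\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\title{On the Space Needed to Store Multicommodity Terminal Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{flow sketch} of an undirected capacitated network with $k$ terminals is a data structure that estimates, for every multicommodity demand on the terminals, what multiple of the demand can be routed. A \emph{flow sparsifier} is a second network that serves the same purpose.

Andoni, Gupta and Krauthgamer \cite{AGK14} constructed $(1+\eps)$-approximate sketches of size $(O(\log k)/\eps)^{k^2}$. For constant $\eps$, the published lower bounds are polynomial in $k$, both for sketches and for unrestricted sparsifiers.

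We show that the optimal size of a sketch is $2^{\Theta(k^2)}$ for every fixed $\eps\le 10^{-7}$.
\begin{itemize}
\item Every network has a $(1+\eps)$-approximate flow sketch of $(1/\eps)^{O(k^2)}$ bits.
\item Approximation within $1+10^{-7}$ requires $2^{\Omega(k^2)}$ bits for a sketch, and $2^{\Omega(k^2)}$ vertices for a flow sparsifier of any kind.
\end{itemize}
We also prove a lower bound of $2^{\Omega(k)}$ for every approximation factor below $2$, and show that the exponent $k^2$ cannot persist for factors above $3$.

\medskip\noindent
\textbf{keywords:} Multicommodity flow, Vertex sparsification, Flow sparsifier, Mimicking networks, Sketching, Space lower bounds.
\end{abstract}

\section{Introduction}

Consider a few sites that exchange traffic over a very large network. Their operator wants to know which traffic matrices the network can carry, and has no other interest in its interior. One would like to replace the network by a summary that answers such questions and whose size depends only on the number of sites.

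Let $G$ be an undirected capacitated graph with a set $K$ of $k$ terminals. A demand $d$ prescribes an amount of flow between each two terminals, and $\lambda_G(d)$ is the largest multiple of $d$ that can be routed. A \emph{flow sketch} of quality $q$ determines every value $\lambda_G(d)$ up to a factor $q$.

For a single commodity the size of such a summary is understood. The answers are determined by the $2^{k-1}-1$ minimum cuts between complementary sets of terminals, which are the values preserved by the mimicking networks of Hagerup et al.\ \cite{HKNR98}. Khan, Raghavendra, Tetali and V\'egh \cite{KRTV12} proved that these values range over a set of full dimension, and concluded that mimicking networks need $2^{\Omega(k)}$ vertices. Krauthgamer and Rika \cite{KR13} obtained this bound independently, also for exact data structures.

For many commodities there is no comparable table of values. Andoni, Gupta and Krauthgamer \cite{AGK14} showed that a sketch of quality $1+\eps$ exists nevertheless. Their sketch lists the routable points of a grid in the $\binom k2$-dimensional space of demands, and has size $(O(\log k)/\eps)^{k^2}$. It uses little about flows beyond convexity and monotonicity, so one could hope for something far smaller.

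\subsection{Flow Sparsifiers}

The most studied summaries are themselves networks. Following Moitra \cite{Moi09} and Leighton and Moitra \cite{LM10}, a network $H$ containing $K$ is a \emph{flow sparsifier} of quality $q$ if $\lambda_G(d)\le\lambda_H(d)\le q\lambda_G(d)$ for all $d$. When $H$ has no vertices other than $K$, quality $O(\log k/\log\log k)$ is achievable \cite{LM10} and $\Omega(\sqrt{\log k/\log\log k})$ is necessary \cite{MM10}. Additional vertices help in several settings. Chuzhoy \cite{Chu12} obtained constant quality with size depending on the total capacity at the terminals. Quasi-bipartite networks have sparsifiers of quality $1+\eps$ and size $\mathrm{poly}(k/\eps)$ \cite{AGK14}.

The strong lower bounds in the literature assume either exactness or a particular construction. Krauthgamer and Mosenzon \cite{KM23} showed that exact sparsifiers have unbounded size already for six terminals. Chen and Tan \cite{CT24} proved the same for sparsifiers of quality $1+10^{-18}$ that are obtained by contraction. Chen, Tan and Yang \cite{CTY26} showed that contraction-based sparsifiers with $k\cdot2^{(\log k)^{\Omega(1)}}$ vertices can have quality $\Omega((\log k)^{0.3})$ at best. For fixed $\eps$ and unrestricted summaries, the published lower bounds that we know of are polynomial in $k$; see the discussion in \cite{CT24}. This leaves the following question.

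\medskip
\noindent\emph{How much space is needed to store all multicommodity flows among $k$ terminals within a factor $1+\eps$?}

\subsection{Our results}

We answer the question, up to the constant in the exponent, for every sufficiently small constant $\eps$. The upper bound is the easy half. A standard covering argument removes the factor $\log k$ from the bound of \cite{AGK14}, at the price of slow queries.

\begin{theorem}\label{thm:upper}
For $0<\eps\le1/2$, every $k$-terminal network has a flow sketch of quality $1+\eps$ with $(1/\eps)^{O(k^2)}$ bits.
\end{theorem}

Our main result is a matching lower bound.

\begin{theorem}\label{thm:lower}
Every sketching scheme of quality $1+10^{-7}$ uses $2^{\Omega(k^2)}$ bits on some $k$-terminal network. Moreover, there are $k$-terminal networks for which every flow sparsifier of quality $1+10^{-7}$ has $2^{\Omega(k^2)}$ vertices.
\end{theorem}

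Thus, at a small constant accuracy, the flows of an undirected network take about as much space as an arbitrary convex body of the same dimension. In particular they take much more space than all the terminal cuts together.

We have not tried to optimize the constant $10^{-7}$. In Appendix~\ref{app} we show that $2^{\Omega(k)}$ is a lower bound for every fixed quality below $2$, and that $2^{O(k^{3/2}\log k)}$ bits suffice for every fixed quality above $3$. We do not determine the dependence on $\eps$, and Theorem~\ref{thm:upper} concerns sketches only, not sparsifiers.

The plan of the lower bound comes from \cite{KRTV12}. There, networks are scaled and glued along their terminals so that each of exponentially many cut values can be moved while the others stay fixed. A small network has too few parameters to do the same. Full dimension alone does not survive approximation, so we need a quantitative version. We find $2^{\Omega(k^2)}$ demands, each of which can be made routable or unroutable \emph{by a constant factor}, independently of all the others. The main tool is a gadget in which exponentially many capacity constraints on a bundle of commodities coexist without interfering.

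\paragraph{Related Work}
Balcan and Harvey \cite{BH11} proved lower bounds for submodular functions by prescribing high or low values on many nearly disjoint sets, and our demands play the role of their sets. Auxiliary commodities that saturate edges, and so dictate the route of another commodity, were used in \cite{KM23}. Networks on a product space with a coordinate for each commodity appear in the multicut gap of Saks, Samorodnitsky and Zosin \cite{SSZ04}, and the related $\ell_\infty$ geometry is central to \cite{CT24}. We represent a symbol by the values of all Boolean functions on it, which is the long code of Bellare, Goldreich and Sudan \cite{BGS98}.

\section{Preliminaries}

A \emph{network} is a finite undirected graph $G=(V,E)$ with capacities $c_e\ge0$ and a set $K\subseteq V$ of $k$ terminals. A \emph{demand} is a nonzero vector $d\ge0$ indexed by the unordered pairs of terminals. It is \emph{routable} if flows of value $d_{uv}$ between $u$ and $v$ exist simultaneously, with total load at most $c_e$ on each edge $e$. The routable demands, together with $0$, form a compact convex set that is closed under decreasing coordinates. We let $\lambda_G(d)$ be the largest $\lambda$ for which $\lambda d$ lies in this set.

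The \emph{volume} of a length function $\ell:E\to\mathbb R_{\ge0}$ is $\sum_ec_e\ell_e$. Summing the lengths of the flow paths gives
\begin{equation}\label{eq:weak}
\lambda_G(d)\sum_{\{u,v\}}d_{uv}\,\mathrm{dist}_\ell(u,v)\le\sum_ec_e\ell_e .
\end{equation}
By linear programming duality \cite{SM90}, $\lambda_G(d)$ is the minimum of $\sum_{uv\in E}c_{uv}\rho(u,v)$ over all pseudometrics $\rho$ on $V$ with $\sum d_{uv}\rho(u,v)=1$.

Let $L_{uv}$ be the maximum flow between terminals $u$ and $v$. In a connected network let $\Lambda_{uv}$ be the power of two with $\Lambda_{uv}\le L_{uv}<2\Lambda_{uv}$. We call these numbers the \emph{scales} of $G$. Since capacities can have any order of magnitude, a sketch must record them separately, as in \cite{AGK14}. We give them to the decoder for free, in the lower bounds as well as the upper bounds.

\begin{definition}
A \emph{sketching scheme of quality $q$} assigns a bit string to every connected network on the terminal set $K$. Given this string, the scales and any demand $d$, its decoder returns a number between $\lambda_G(d)$ and $q\lambda_G(d)$. Running time is not restricted.
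\end{definition}

We need one simple fact about small changes of capacity.

\begin{lemma}\label{lem:perturb}
Suppose every nonzero entry of $d$ is at least $1$. Adding capacity at most $\xi$ between each of $p$ pairs of vertices increases $\lambda_G(d)$ by at most $p\xi$.
\end{lemma}
\begin{proof}
Let $\rho$ be an optimal pseudometric. Since $\sum d_{uv}\rho(u,v)=1$, we have $\rho(u,v)\le1$ whenever $d_{uv}>0$. Hence $\min(\rho,1)$ is also optimal. The new capacities raise its cost by at most $p\xi$.
\end{proof}

\section{Upper Bound on the Size of Flow Sketches}

\begin{theorem}[Restatement of Theorem~\ref{thm:upper}]
For $0<\eps\le1/2$, every $k$-terminal network has a flow sketch of quality $1+\eps$ with $(1/\eps)^{O(k^2)}$ bits.
\end{theorem}
\begin{proof}
Put $n=\binom k2$ and $\delta=\eps/4$. Let $\mathcal B\subseteq\mathbb R^n$ consist of $0$ and all vectors whose entrywise absolute value is routable. This is the unit ball of a norm, in which the coordinate vector of the pair $\{u,v\}$ has length $1/L_{uv}$.

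Take a maximal subset of $\mathcal B$ with pairwise distances greater than $\delta$. The balls of radius $\delta/2$ around its points are disjoint and lie in $(1+\delta/2)\mathcal B$, so it has at most $(1+2/\delta)^n$ points. Round coordinate $\{u,v\}$ of each point towards zero, to an integer multiple of $\delta\Lambda_{uv}/n$. Each point stays in $\mathcal B$ and moves by at most $\delta$. The sketch is the resulting set $Z$. Each coordinate is specified by an integer of absolute value at most $2n/\delta$, so the size is as claimed.

Every point of $\mathcal B$ is within $2\delta$ of $Z$. For every linear functional $f$ we therefore have $\max_{\mathcal B}f\le\max_Zf+2\delta\max_{\mathcal B}f$, and so
\[
(1-2\delta)\mathcal B\subseteq\mathrm{conv}(Z)\subseteq\mathcal B .
\]
The decoder finds the largest $\lambda$ with $\lambda d\in\mathrm{conv}(Z)$ and returns $\lambda/(1-2\delta)$. The quality is $1/(1-2\delta)\le1+\eps$.
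\end{proof}

\section{Superexponential Lower Bound}

We first reduce the lower bound to the construction of many independent demands. We then describe the basic gadget, and finally assemble the networks.

\subsection{Free Families of Demands}

\begin{definition}
A family $\mathcal Q$ of demands on $k$ terminals is \emph{$\alpha$-free} if for every $I\subseteq\mathcal Q$ there is a network $G_I$ with
\[
\lambda_{G_I}(d)\ge1\quad(d\in I),\qquad \lambda_{G_I}(d)\le1/\alpha\quad(d\in\mathcal Q\setminus I).
\]
We also require that each $d\in\mathcal Q$ has total value at most $k^2$ and nonzero entries at least $1$.
\end{definition}

\begin{lemma}\label{lem:count}
Fix $\alpha>q\ge1$ and $c>0$, and let $k$ be sufficiently large. Suppose there is an $\alpha$-free family of $N\ge2^{ck}$ demands. Then every sketching scheme of quality $q$ uses at least $N/2$ bits on some network, and some network has no flow sparsifier of quality $q$ with at most $N^{1/3}$ vertices.
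\end{lemma}
\begin{proof}
For sketches, we modify $G_I$ so that its scales carry little information. Make each terminal an ordinary vertex, and attach a new terminal to it by an edge of capacity $k^2$. The demands in $I$ stay routable and no value of $\lambda$ increases. Then add capacity $k^{-3}$ between every two terminals. By Lemma~\ref{lem:perturb}, the demands outside $I$ now have $\lambda\le1/\alpha+1/k<1/q$. So $I$ is the set of $d\in\mathcal Q$ on which the decoder returns at least $1$. All $L_{uv}$ lie in $[k^{-3},k^2+1]$, so there are only $(O(\log k))^{k^2}$ possibilities for the scales. As there are $2^N$ sets $I$, some sketch has $N-O(k^2\log\log k)\ge N/2$ bits.

For sparsifiers, suppose every $G_I$ has one on $n$ vertices, adding isolated vertices if necessary. Merge parallel edges and lower all capacities above $k^2$ to $k^2$. The demands in $I$ stay routable, since a routing along simple paths loads no edge by more than the total demand. Next round every capacity up to a multiple of $\xi=(1-q/\alpha)/n^2$. By Lemma~\ref{lem:perturb}, the demands outside $I$ have $\lambda\le q/\alpha+\xi\binom n2<1$. Hence the rounded network determines $I$, and $(k^2/\xi+2)^{n^2}\ge2^N$. For large $k$ this forces $n>N^{1/3}$.
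\end{proof}

\subsection{Switches and Hubs}

\begin{definition}
A \emph{switch} $\theta$ has a weight $\omega_\theta>0$ and a finite set $D_\theta$ of at least two \emph{directions}. Its \emph{ports} are the vertices of the cube $\{0,1\}^{D_\theta}$. When set to direction $\sigma$, it asks for $\omega_\theta2^{1-|D_\theta|}$ units of flow between the two ends of every cube edge parallel to $\sigma$. A \emph{setting} $i=(i_\theta)$ of a list of switches chooses one direction for each of them.
\end{definition}

A switch asks for $\omega_\theta$ units in total. The amount at each port is the same in every direction, and only the pairing of the ports changes. This will let us keep the edges at the ports saturated whatever the setting is.

\begin{definition}
In a network containing all the ports, a length function \emph{stretches} the setting $w$ if any two distinct ports are at distance at least $1$, and any two ports of the same switch $\theta$ that differ in coordinate $w_\theta$ are at distance at least $2$.
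\end{definition}

The next lemma is the heart of the proof. It builds a network, which we call a \emph{hub}, for any prescribed set of settings. The volume needed to stretch $w$ depends on a maximum over this set rather than a sum, so the set may be enormous.

\begin{lemma}\label{lem:hub}
Let $0<\gamma\le1/20$, and let $\mathcal F$ be any set of settings of a list of at least three switches. There is a network that routes each setting in $\mathcal F$, and in which every setting $w$ is stretched by a length function of volume
\begin{equation}\label{eq:hub}
(1+\gamma)\sum_\theta\omega_\theta+\frac12\,\E\max_{i\in\mathcal F}\ \sum_{\theta:\,i_\theta=w_\theta}\omega_\theta W_\theta .
\end{equation}
An empty maximum is $0$. The $W_\theta$ are independent nonnegative random variables that satisfy, for all $T>0$,
\begin{equation}\label{eq:W}
\E W_\theta=2(1-\gamma),\qquad
\E\big[W_\theta\one_{W_\theta>T}\big]\le\frac3{\gamma T},\qquad
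\Pr\Big[W_\theta\ge\frac{1-\gamma}\gamma\Big]\ge\frac\gamma2 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{States.} A \emph{state} $y$ consists of a bit $y_{w,\theta}$ for every setting $w$, in $\mathcal F$ or not, and every switch $\theta$. For $\sigma\in D_\theta$, the \emph{register} $(\theta,\sigma)$ consists of the bits $y_{w,\theta}$ with $w_\theta=\sigma$. The registers partition the bits. Each has at least four bits, because there are at least three switches.

A \emph{sweep} of a register with $n$ bits starts from $0^n$ and changes the bits to $1$ one at a time, in uniformly random order. Let $\pi$ be the law of the register after a uniformly random number of steps in $\{0,\dots,n\}$. Thus $\pi(z)=1/\big((n+1)\binom n{|z|}\big)$, where $|z|$ counts the ones, and every bit is unbiased under $\pi$. For $b\in\{0,1\}$, let $\nu^b$ be the law that gives $b^n$ with probability $1-\gamma$ and a sample of $\pi$ with probability $\gamma$. Put $\nu=(\nu^0+\nu^1)/2$.

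Let $\mu$ be the law of a state whose registers are independent samples of $\nu$. For a port $h$ of $\theta$, define $\mu_{\theta,h}$ in the same way, except that each register $(\theta,\sigma)$ has law $\nu^{h_\sigma}$.

\smallskip
\emph{The graph.} A \emph{$w$-gate} is a state in which the bits $(y_{w,\theta})_\theta$ have been erased. The vertices of the hub are the ports, the states and the gates. Port $h$ of $\theta$ is joined to each state $y$ by a \emph{leg} of capacity $\omega_\theta2^{1-|D_\theta|}\mu_{\theta,h}(y)$. For every $w$, each state is joined to its $w$-gate by a \emph{$w$-spoke}, whose capacity is fixed below.

\smallskip
\emph{The flows.} Fix a setting $i$ and a switch $\theta$, and let $\sigma=i_\theta$. Consider ports $h,h'$ that differ only in coordinate $\sigma$, with $h_\sigma=0$. We route their demand along the following random path. Draw all registers except $(\theta,\sigma)$ from $\mu_{\theta,h}$. They keep these values along the path.
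\begin{itemize}
\item With probability $\gamma$, draw register $(\theta,\sigma)$ from $\pi$. Go from $h$ to the resulting state, and from there to $h'$.
\item Otherwise, go from $h$ to the state in which this register is zero, perform a sweep of it, and leave to $h'$. The step that changes bit $y_{w,\theta}$ passes through a $w$-gate.
\end{itemize}
The first state on the path has law $\mu_{\theta,h}$ and the last has law $\mu_{\theta,h'}$. So every leg carries exactly its capacity.

Now fix $w$. Switch $\theta$ uses $w$-spokes only if $i_\theta=w_\theta$. For a value $z$ of register $(\theta,w_\theta)$, let $\phi(z)$ be the probability that a sweep is at $z$ just before or just after it changes bit $y_{w,\theta}$. If $r\in\{1,\dots,n\}$ bits of $z$ have the same value as that bit, counting the bit itself, then
\begin{equation}\label{eq:phi}
\phi(z)=\frac1{r\binom nr}=\frac{n+1}r\,\pi(z).
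\end{equation}
For each $r$ there are $2\binom{n-1}{r-1}$ such $z$, and their values $\phi(z)$ sum to $2/n$.

Averaged over the cube edges parallel to $w_\theta$, all the other registers are independent with law $\nu$. Hence, if $i_\theta=w_\theta$, switch $\theta$ loads the $w$-spoke at $y$ by $\mu(y)\,\omega_\theta W_\theta(y)$, where
\[
W_\theta(y)=(1-\gamma)\,\frac{\phi(z)}{\nu(z)},\qquad z=\text{register $(\theta,w_\theta)$ of }y .
\]
We give this spoke the capacity
\[
\mu(y)\max_{i\in\mathcal F}\sum_{\theta:\,i_\theta=w_\theta}\omega_\theta W_\theta(y).
\]
Then each setting in $\mathcal F$ is routable.

Under $\mu$ the $W_\theta$ are independent, since they depend on different registers. Their mean is $(1-\gamma)\sum_z\phi(z)=2(1-\gamma)$. As $\nu\ge\gamma\pi$, equation \eqref{eq:phi} shows that $W_\theta>T$ implies $r<(n+1)/(\gamma T)$. Therefore
\[
\E[W_\theta\one_{W_\theta>T}]\le\frac2n\cdot\frac{n+1}{\gamma T}\le\frac3{\gamma T}.
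\]
If $z\notin\{0^n,1^n\}$, then $\nu(z)=\gamma\pi(z)$ and so $W_\theta\ge(1-\gamma)/\gamma$. This event has probability $\gamma(n-1)/(n+1)\ge\gamma/2$, which completes the proof of \eqref{eq:W}.

\smallskip
\emph{The lengths.} Give the $w$-spokes length $1/2$ and all other spokes length $0$. Give the leg between port $h$ of $\theta$ and state $y$ the length $\frac12+|y_{w,\theta}-h_{w_\theta}|$. Under $\mu_{\theta,h}$ this length has mean $(1+\gamma)/2$, and the legs of $\theta$ have total capacity $2\omega_\theta$. So the volume is \eqref{eq:hub}.

A path between distinct ports uses at least two legs, and so has length at least $1$. For the other condition, fix $\theta$ and define a function $\psi$ on the vertices. It equals $y_{w,\theta}$ on states and on gates that are not $w$-gates. It equals $1/2$ on $w$-gates and on ports of other switches. On a port $h$ of $\theta$ it equals $-1/2$ if $h_{w_\theta}=0$, and $3/2$ otherwise. Across each edge, $\psi$ changes by at most the length of the edge. Hence ports of $\theta$ that differ in coordinate $w_\theta$ are at distance at least $2$.
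\end{proof}

We use two kinds of hub. Put $T=3/\gamma^2$ and $\beta=\gamma^3/3$, so that $3/(\gamma T)=T\beta=\gamma$. The first kind, a \emph{selector}, accepts an arbitrary set of words of a code and rejects the others.

\begin{lemma}\label{lem:selector}
Take $m\ge3$ switches of weight $\omega$, and let $\mathcal J$ be a set of settings, any two of which agree on at most $\beta m$ switches. For every $I\subseteq\mathcal J$ there is a network that routes each setting in $I$, and in which each $w\in\mathcal J\setminus I$ can be stretched with volume at most $(1+2\gamma)\omega m$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:hub} with $\mathcal F=I$. For $w\in\mathcal J\setminus I$, each sum in \eqref{eq:hub} has at most $\beta m$ terms. The maximum is thus at most $\omega\big(T\beta m+\sum_\theta W_\theta\one_{W_\theta>T}\big)$, whose mean is at most $2\gamma\omega m$.
\end{proof}

The second kind, a \emph{reader}, ties the direction of one switch to an arbitrary Boolean function of the directions of $m$ others. From now until the end of the section, $m$ is a sufficiently large integer and
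\[
\gamma=\frac1{20},\qquad\omega=\frac m{18T}=\frac m{21600}.
\]
Let $M$ be the largest power of two with $M\le e^{\gamma m/128}$. Fix a set $\mathcal R\subseteq\{1,2\}^m$ of $M$ words, any two of which differ in at least $m/4$ places. A greedy choice gives at least $e^{m/8}$ such words, because by Hoeffding's inequality a Hamming ball of radius $m/4$ contains at most an $e^{-m/8}$ fraction of all words.

\begin{lemma}\label{lem:reader}
Take $m$ \emph{input} switches of weight $2$ and one \emph{output} switch of weight $2\omega$, all with directions $\{1,2\}$. For every $h\in\{0,1\}^{\mathcal R}$ there is a network $R_h$ such that for every $j\in\mathcal R$:
\begin{enumerate}
\item[(a)] the setting with inputs $j$ and output $1+h_j$ is routable;
\item[(b)] the setting with inputs $j$ and the opposite output $2-h_j$ can be stretched with volume at most $4m+(2+4\gamma)\omega$.
\end{enumerate}
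\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:hub} with $\mathcal F=\{(i,1+h_i):i\in\mathcal R\}$. This gives (a). For (b), let $w=(j,2-h_j)$. Write $W_1,\dots,W_m$ for the variables of the inputs and $W_0$ for that of the output, and put
\[
Y=\min_{i\in\mathcal R\setminus\{j\}}\ \sum_{t:\,i_t\ne j_t}W_t .
\]
For $i=j$ the sum in \eqref{eq:hub} is $2\sum_{t=1}^mW_t$. For $i\ne j$ it is at most $2\sum_{t=1}^mW_t-2Y+2\omega W_0$. So the volume is at most
\[
(1+\gamma)(2m+2\omega)+2(1-\gamma)m+\E(\omega W_0-Y)_+
=4m+(2+2\gamma)\omega+\E(\omega W_0-Y)_+ .
\]
Fix $i\ne j$. By \eqref{eq:W}, the number of $t$ with $i_t\ne j_t$ and $W_t\ge(1-\gamma)/\gamma$ has mean at least $\gamma m/8$. By the Chernoff bound it is at least $\gamma m/16$, except with probability $e^{-\gamma m/64}$. A union bound over $i$ gives $Y\ge(1-\gamma)m/16\ge m/18=\omega T$, except with probability $e^{-\gamma m/128}$. Since $W_0$ is independent of $Y$,
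\[
\E(\omega W_0-Y)_+\le\omega\,\E[W_0\one_{W_0>T}]+2\omega e^{-\gamma m/128}\le2\gamma\omega . \qedhere
\]
\end{proof}

\subsection{The Hard Networks}

A selector whose ports are the terminals has only $O(k)$ switches, each with few directions. To reach the exponent $k^2$ we use a selector with $m$ switches that have $M=2^{\Omega(m)}$ directions each. Its ports are far too many to be terminals, so we must control them indirectly.

The demand encodes an $m\times m$ matrix. In the first stage, a $4$-cycle transfers each entry to a pair of commodities belonging to its column. In the second, the column commodities present each row to readers for all Boolean functions $h$. In the third, a pair of commodities belonging to the row takes the outputs to the selector, where they set one switch to that row.

\paragraph{The code.}
Identify $\mathcal R$ with the field of order $M$, and note that $M\ge m$. Let $\mathcal J\subseteq\mathcal R^m$ consist of the evaluations, at $m$ distinct points, of all polynomials of degree at most $\beta m$. Two words of $\mathcal J$ agree in at most $\beta m$ positions, and
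\begin{equation}\label{eq:N}
|\mathcal J|\ge M^{\beta m}=2^{\Omega(m^2)}.
\end{equation}
We view $J\in\mathcal J$ as a matrix with rows $J_s\in\mathcal R$ and entries $J_{st}\in\{1,2\}$.

\paragraph{The demands.}
In the square $\{0,1\}^2$ put $e_1=10$ and $e_2=01$. Call $00,11$ \emph{even} and $10,01$ \emph{odd}. A bar denotes the complement of a bit string. For $s,t\in\{1,\dots,m\}$ and $b\in\{0,1\}$ we have the $12m$ terminals
\[
A_{s,x},\ B_{t,x},\ B'_{t,x}\quad(x\text{ even}),\qquad A'_{t,x}\quad(x\text{ odd}),\qquad C_{s,b},\ C'_{s,b}.
\]
The demand $d^J$ consists of the following commodities, for all $s,t,b$ and all even $x$:
\begin{itemize}
\item an \emph{entry commodity} of value $1$ from $A_{s,x}$ to $A'_{t,\,x\oplus e_{J_{st}}}$;
\item a \emph{column commodity} of value $m$ from $B_{t,x}$ to $B'_{t,\bar x}$;
\item a \emph{row commodity} of value $\omega$ from $C_{s,b}$ to $C'_{s,b}$.
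\end{itemize}
Only the entry commodities depend on $J$, and they determine it. The total value is at most $5m^2$, and all nonzero entries are at least $1$.

\paragraph{The network.}
Fix $I\subseteq\mathcal J$. The network $G_I$ is made of the following disjoint \emph{parts}:
\begin{itemize}
\item the terminals, each a part by itself;
\item for all $s,t$, a $4$-cycle $Q_{s,t}$ on the corners $\{0,1\}^2$, with unit capacities;
\item for all $s$ and all $h\in\{0,1\}^{\mathcal R}$, a copy $R_{s,h}$ of the reader $R_h$, with capacities multiplied by $2^{-M}$;
\item the selector $S$ for $I$ from Lemma~\ref{lem:selector}, with $m$ switches of weight $\omega$ and direction set $\mathcal R$. We write $(s,g)$ for port $g\in\{0,1\}^{\mathcal R}$ of its switch $s$.
\end{itemize}
The parts are joined by the edges in Table~\ref{tab:wires}, which we call \emph{wires}.

\begin{table}[ht]
\centering
\begin{tabular}{llll}
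\hline\hline
One end & Other end & Range & Capacity\\
\hline
$A_{s,x}$ & corner $x$ of $Q_{s,t}$ & $x$ even & $1$\\
corner $x$ of $Q_{s,t}$ & $A'_{t,x}$ & $x$ odd & $1$\\
\hline
$B_{t,x}$ & corner $x$ of $Q_{s,t}$ & $x$ even & $1$\\
corner $x$ of $Q_{s,t}$ & port $x$ of input $t$ of $R_{s,h}$ & $x$ odd & $2^{-M}$\\
port $x$ of input $t$ of $R_{s,h}$ & $B'_{t,x}$ & $x$ even & $2^{-M}$\\
\hline
$C_{s,b}$ & output port $bb$ of $R_{s,h}$ & $b=0,1$ & $\omega2^{-M}$\\
output port $10$ of $R_{s,h}$ & $(s,h)$ & & $\omega2^{-M}$\\
output port $01$ of $R_{s,h}$ & $(s,\bar h)$ & & $\omega2^{-M}$\\
$(s,g)$ & $C'_{s,b}$ & $b=0,1$ & $\omega2^{-M}$\\
\hline
\end{tabular}
\caption{The wires, for all values of the indices $s,t,h,g$ that occur in each line. The first five lines have total capacity $10m^2$, and the last four have total capacity $6\omega m$.}
\label{tab:wires}
\end{table}

The wiring of the outputs has the following property for every $j\in\mathcal R$. It is checked directly in the two cases $h_j=0$ and $h_j=1$.
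\begin{quote}
$(*)$ In $R_{s,h}$, the output port next to $bb$ in direction $1+h_j$ is wired to a port $(s,g)$ with $g_j=b$. The one next to $bb$ in direction $2-h_j$ is wired to a port $(s,g)$ with $g_j\ne b$.
\end{quote}

\begin{claim}\label{cl:yes}
If $J\in I$, then $d^J$ is routable in $G_I$.
\end{claim}
\begin{proof}
The two entry commodities of $(s,t)$ enter $Q_{s,t}$ at its even corners, use its two edges in direction $J_{st}$, and leave at the odd corners.

The column commodity from $B_{t,x}$ sends one unit to each $Q_{s,t}$. There it crosses an edge in the other direction, $3-J_{st}$, and arrives at an odd corner. It then splits equally among the readers $R_{s,h}$. In each of them it crosses input $t$ in direction $J_{st}$, reaches port $\bar x$, and leaves to $B'_{t,\bar x}$.

Fix $s$ and put $j=J_s$. The row commodity from $C_{s,b}$ splits equally among the readers $R_{s,h}$, and crosses each output switch in direction $1+h_j$. The traffic in $R_{s,h}$ is now $2^{-M}$ times the setting $(j,1+h_j)$, which is routable by Lemma~\ref{lem:reader}(a).

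Port $(s,g)$ of the selector has two wires from readers. By $(*)$ it receives $2\omega2^{-M}$ units, all of the commodity with $b=g_j$. Half of this goes directly to $C'_{s,b}$. The other half crosses $S$ to the port that differs from $g$ only in coordinate $j$, and goes from there to $C'_{s,b}$. Counting both orientations, each cube edge of switch $s$ parallel to $j$ asks for $\omega2^{1-M}$ units. So the traffic in $S$ is the setting $J$, which is routable because $J\in I$. Every wire and every edge of a $4$-cycle carries exactly its capacity.
\end{proof}

\begin{claim}\label{cl:no}
If $J\in\mathcal J\setminus I$, then $\lambda_{G_I}(d^J)\le1/(1+4\cdot10^{-7})$.
\end{claim}
\begin{proof}
We define a length function as follows, writing $j=J_s$ when $s$ is understood.
\begin{itemize}
\item Every wire has length $4$, except that the wire from $(s,g)$ to $C'_{s,b}$ has length $6$ if $g_j=b$.
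\item In $Q_{s,t}$, the two edges in direction $J_{st}$ have length $2$, and the other two have length $0$.
\item In $R_{s,h}$ we use twice the lengths that stretch $(j,2-h_j)$ in Lemma~\ref{lem:reader}(b).
\item In $S$ we use the lengths that stretch $J$ in Lemma~\ref{lem:selector}.
\end{itemize}
The wires have volume $4(10m^2+6\omega m)+2\omega m$, and the $4$-cycles have volume $4m^2$. The readers have volume at most $2m\big(4m+(2+4\gamma)\omega\big)$, and the selector at most $(1+2\gamma)\omega m$. The total is at most
\begin{equation}\label{eq:vol}
52m^2+(31+10\gamma)\omega m=52m^2+31.5\,\omega m .
\end{equation}
We next bound the distance between the ends of each commodity. Between two consecutive wires a path stays inside one part, so the guarantees for that part apply.

\smallskip
\emph{Entry commodities have distance at least $10$.} A path with three or more wires has length at least $12$. Any other path has two wires and passes through $Q_{s,t}$, the only part adjacent to both ends. It crosses $Q_{s,t}$ in direction $J_{st}$, so its length is at least $8+2$.

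\smallskip
\emph{Column commodities have distance at least $16$.} This is clear for paths with four or more wires. The terminal $B_{t,x}$ is wired only to the cycles $Q_{s,t}$, and $B'_{t,\bar x}$ only to readers. So any other path has three wires. It goes from $x$ to an odd corner $x'$ in some $Q_{s,t}$, and then from port $x'$ to port $\bar x$ of input $t$ in some $R_{s,h}$.

If $x'=x\oplus e_{J_{st}}$, the path pays at least $2$ in the cycle. It also pays at least $2$ in the reader, since $x'\ne\bar x$. Otherwise $x'$ and $\bar x$ differ in coordinate $J_{st}$, and it pays at least $4$ in the reader. In both cases the length is at least $12+4$.

\smallskip
\emph{Row commodities have distance at least $16$.} Again we need only consider paths with fewer than four wires. The terminal $C_{s,b}$ is wired only to the readers $R_{s,h}$, and $C'_{s,b}$ only to $S$. So such a path has three wires. It crosses the output switch of some $R_{s,h}$ from $bb$ to an odd port, enters $S$ at a port $(s,g)$, and leaves $S$ at a port $(s,g')$, possibly the same one.

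If $g_j\ne b$, then by $(*)$ the output switch was crossed in direction $2-h_j$, at a cost of at least $4$. Suppose $g_j=b$. The reader still costs at least $2$. If $g'_j=b$, the last wire has $2$ extra units of length. If $g'_j\ne b$, the path pays at least $2$ inside $S$. In every case the length is at least $12+4$.

\smallskip
The three kinds of commodity have total values $2m^2$, $2m^2$ and $2\omega m$. The sum of value times distance is therefore at least $52m^2+32\omega m$. By \eqref{eq:weak}, \eqref{eq:vol} and $m=21600\,\omega$,
\[
\lambda_{G_I}(d^J)\le\frac{52m+31.5\,\omega}{52m+32\,\omega}=1-\frac1{2246464}\le\frac1{1+4\cdot10^{-7}} . \qedhere
\]
\end{proof}

\begin{theorem}[Restatement of Theorem~\ref{thm:lower}]
Every sketching scheme of quality $1+10^{-7}$ uses $2^{\Omega(k^2)}$ bits on some $k$-terminal network. Moreover, there are $k$-terminal networks for which every flow sparsifier of quality $1+10^{-7}$ has $2^{\Omega(k^2)}$ vertices.
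\end{theorem}
\begin{proof}
Take $m=\lfloor k/12\rfloor$ and leave the remaining terminals isolated. By Claims~\ref{cl:yes} and~\ref{cl:no}, the family $\{d^J:J\in\mathcal J\}$ is $(1+4\cdot10^{-7})$-free. By \eqref{eq:N} it has $2^{\Omega(k^2)}$ members. Now apply Lemma~\ref{lem:count}.
\end{proof}

Together with Theorem~\ref{thm:upper}, this determines the size of flow sketches.

\begin{corollary}
For every fixed $0<\eps\le10^{-7}$, the optimal worst-case size of a flow sketch of quality $1+\eps$ for $k$ terminals is $2^{\Theta(k^2)}$ bits.
\end{corollary}

\appendix
\section{Bounds for Larger Approximation Factors}\label{app}

\subsection{Quality Below Two}

\begin{theorem}
For every fixed $1\le q<2$, flow sketches of quality $q$ need $2^{\Omega(k)}$ bits, and flow sparsifiers of quality $q$ need $2^{\Omega(k)}$ vertices, in the worst case.
\end{theorem}
\begin{proof}
Choose $0<\gamma\le1/20$ with $\alpha=2/(1+2\gamma)>q$. Put $\beta=\gamma^3/3$ and $D=\lceil2/\beta\rceil$. Take $m=\lfloor k/2^D\rfloor$ switches with $D$ directions and weight $\omega=2^{D-1}$, and make their ports terminals. Each setting is then a demand with entries $0$ and $1$ and total value $\omega m\le k$.

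By Hoeffding's inequality, a random setting agrees with a given one on more than $\beta m$ switches with probability at most $e^{-\beta^2m/2}$. A greedy choice thus gives a set $\mathcal J$ as in Lemma~\ref{lem:selector}, of size $2^{\Omega(k)}$. The selector for $I\subseteq\mathcal J$ routes the settings in $I$. For $w\in\mathcal J\setminus I$, it has a length function of volume at most $(1+2\gamma)\omega m$ under which every commodity of $w$ has distance at least $2$. By \eqref{eq:weak}, $\mathcal J$ is $\alpha$-free, and Lemma~\ref{lem:count} applies.
\end{proof}

\subsection{Quality Above Three}

We use the greedy spanner of Alth\"ofer et al.\ \cite{ADD93}. For every pseudometric $\rho$ on $k$ points and every integer $p\ge1$, it is a connected graph on these points with $O(k^{1+1/p})$ edges, weighted by $\rho$, whose distances lie between $\rho$ and $(2p-1)\rho$.

\begin{theorem}
For every integer $p\ge2$ and $0<\eps\le1/2$, every network has a flow sketch of quality $(2p-1)/(1-\eps)$ with $(k/\eps)^{O(k^{1+1/p})}$ bits.
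\end{theorem}
\begin{proof}
Put $\eta_{uv}=\eps/(k^3\Lambda_{uv})$. Let $X$ be the set of all numbers $l\eta_{uv}$, over all terminal pairs and all integers $0\le l\le\lceil k^3/\eps\rceil$. Consider the connected graphs $\Gamma$ on $K$ that have weights in $X$ and no more edges than the spanner bound. There are $(k/\eps)^{O(k^{1+1/p})}$ of them. Write $\Gamma(d)=\sum d_{uv}\,\mathrm{dist}_\Gamma(u,v)$. The sketch marks those $\Gamma$ for which $\Gamma(d')\le2p-1$ for all routable $d'$. The decoder returns $(2p-1)/\max\Gamma(d)$, with the maximum taken over the marked graphs.

By homogeneity assume $\lambda_G(d)=1$. Then the answer is at least $1$, and it remains to find a marked $\Gamma$ with $\Gamma(d)\ge1-\eps$. An optimal dual pseudometric $\rho$ has $\sum d_{uv}\rho(u,v)=1$, and $\sum d'_{uv}\rho(u,v)\le1$ for all routable $d'$. In particular $\rho(u,v)\le1/\Lambda_{uv}$. Take a spanner of $\rho$ on $K$ and round its weights down to $X$. The resulting graph $\Gamma$ is marked.

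Consider a simple path from $u$ to $v$ in $\Gamma$. Each of its edges either keeps weight at least $1/\Lambda_{uv}$ or loses at most $\eta_{uv}$ in the rounding. Hence $\mathrm{dist}_\Gamma(u,v)\ge\rho(u,v)-k\eta_{uv}$. Since $d_{uv}<2\Lambda_{uv}$, we get $\Gamma(d)\ge1-\binom k2\cdot2\eps/k^2\ge1-\eps$.
\end{proof}

\end{document}
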